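\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Toe}{\mathsf{T}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\avg}[1]{\langle\!\langle #1\rangle\!\rangle_t}
\allowdisplaybreaks

\begin{document}

\title[The Benjamin-Ono equation with white noise]{The Benjamin-Ono equation with finite-dimensional white noise: sharp growth of Sobolev norms and energy spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

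\begin{abstract}
We determine the long-time behavior of the periodic Benjamin-Ono equation driven by a smooth finite-dimensional force that is white in time. Almost surely, the energy grows linearly and spreads evenly over the frequencies $1\ll|k|\lesssim\sqrt t$, and the $H^s$-norm has the exact order $t^{(1+s)/2}$ in time average for every $s>-1/2$. The spectrum of the Lax operator has a deterministic Gaussian limit shape. The proofs rest on a virial identity for the Baker-Akhiezer function inside the unit disc. The same identity shows that every large solution under a moderate force moves energy to frequencies comparable with its $L^2$-norm.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the forced Benjamin-Ono (BO) equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{BO}
\left\{\begin{array}{l}
\partial_tu+\mathcal H\partial_x^2u+u\partial_xu=\eta,\\
u(0,x)=u_0(x),
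\end{array}\right.
\end{equation}
where $\mathcal H$ is the Fourier multiplier $-i\,{\rm sgn}(k)$ and $u_0$ is real, smooth and of mean zero. Unless otherwise stated, the force is
\begin{equation}\label{noise}
\eta(t,x)=\sum_{l=1}^d\varphi_l(x)\frac{d\beta_l}{dt},\qquad \sigma^2:=\sum_{l=1}^d\|\varphi_l\|^2>0.
\end{equation}
Here the $\beta_l$ are independent standard Brownian motions, the $\varphi_l$ are smooth real functions of mean zero, and $\|\cdot\|$ is the norm of $L^2(\T,dx/2\pi)$. The basic example is $\varphi_1=\sin x$, $\varphi_2=\cos x$. A single profile is also allowed.

The question is whether the energy injected at large scales reaches small scales, how fast it does so, and how it is then distributed among the Fourier modes.

Without force, the equation is integrable and its solutions are almost periodic in time \cite{GK,GKT}. Zhao \cite{Zhao} proved that \eqref{BO} is approximately controllable through the modes $\sin x$ and $\cos x$. Following an idea of Duca and Nersesyan \cite{DN}, he deduced that a nondegenerate random force on these modes, square integrable in time on each period, makes the $H^s$-norm almost surely unbounded for $0<s\le1$. This argument gives no rate. It works by making the $L^2$-norm large, so it does not detect a transfer between frequencies either.

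Sharp rates are known for linear Schr\"odinger equations with Markovian potentials \cite{EKS}. Sharp time-averaged bounds for Sobolev norms and spectra are known for the viscous Burgers equation \cite{Bor}. For randomly forced nonlinear Schr\"odinger equations, Huang and Kuksin \cite{HK} obtain upper and lower bounds of different orders. We are not aware of an earlier determination of the energy spectrum for a nonlinear dispersive equation with additive forcing.

To state the main result, let $P_K$ be the projection on the modes $|k|\le K$, let $\|\cdot\|_s$ be the $H^s$-norm, and put $\avg{G}=t^{-1}\int_t^{2t}G(\tau)d\tau$.

\begin{theorem}[Growth and energy spectrum]\label{thm1}
There is $K_0\ge1$ such that, almost surely, the solution of \eqref{BO},\eqref{noise} has the following properties for all sufficiently large $t$.
\begin{enumerate}
\item[(i)] $\big|\|u(t)\|^2-\sigma^2t\big|\le t^{3/4}\log^2t$, and $\|u(t)\|_s\le C_st^{(1+s)/2}$ for $s\ge0$.
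\item[(ii)] For all $K\ge K_0$,
$$\avg{\|P_Ku\|^2}\asymp\sqrt t\,\min\{K,\sqrt t\}.$$
\item[(iii)] For $s\in\R$,
$$
\avg{\|u\|_s^2}\asymp\begin{cases}t^{1+s},&s>-1/2,\\ \sqrt t\log t,&s=-1/2,\\ \sqrt t,&s<-1/2.\end{cases}
$$
\item[(iv)] Given $\gamma\in(0,1)$, all $\tau\in[t,t+1]$ outside a set of measure at most $C\gamma$ satisfy
$$\|u(\tau)\|_s\ge\tfrac\sigma2\gamma^st^{(1+s)/2}\quad\text{for every }s\ge0.$$
\end{enumerate}
All constants are deterministic and depend only on the $\varphi_l$ and on $s$. The threshold for $t$ is random. It may depend on $u_0,s,\gamma$, but not on $K$.
\end{theorem}

By (ii) there is $\Lambda>1$ such that the mean of $\avg{|\widehat u(k)|^2}$ over the shell $K<|k|\le\Lambda K$ is of order $\sqrt t$ whenever $K_0\le K\le\sqrt t/\Lambda$. By (i) the spectrum decays faster than any power beyond $\sqrt t$. Thus energy is equipartitioned, up to constants, behind a front that moves like $\sqrt t$. For the linear equation, in contrast, $\E\|u(t)\|_s^2$ grows linearly for every $s$.

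The conserved quantities can be found exactly. Let $\lambda_0<\lambda_1<\cdots$ be the eigenvalues of the Lax operator $L=D+\Toe_{u/2}$ (see the notation below), and set
\begin{equation}\label{rho}
\rho=\sum_{j\ge0}1_{[\lambda_j,\lambda_j+1)},\qquad p_n=-n\int_\R y^{n-1}\big(\rho(y)-1_{\{y>0\}}\big)dy.
\end{equation}
The $p_n$ generate the conservation laws of the unforced equation \cite{GK,Moll}. For instance, $4p_2=\|u\|^2$ and $8p_3=[u^3]+3\||D|^{1/2}u\|^2$, where $[\,\cdot\,]$ is the mean. Let $Y$ be a standard normal variable and $\Phi_t(y)=\Pb\{\frac12\sigma\sqrt t\,Y\le y\}$.

\begin{theorem}[Gaussian limit shape]\label{thm2}
Almost surely, as $t\to\infty$,
$$
\sup_{y\in\R}\Big|\#\{j;\lambda_j(t)\le y\}-\int_{-\infty}^y\Phi_t\Big|=o(\sqrt t),\qquad
\frac{p_n(t)}{t^{n/2}}\to\Big(\frac\sigma2\Big)^n\E Y^n\quad(n\ge1).
$$
\end{theorem}

The limit depends on the force only through $\sigma$. The field $u$ itself is far from Gaussian: the case $n=3$ and Theorem \ref{thm1}(iii) give $-\avg{[u^3]}\asymp t^{3/2}$. In particular, the nonlinear and dispersive parts of the Hamiltonian remain of the same order.

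The mechanism of transfer is deterministic and applies to any force, including $\eta=0$.

\begin{theorem}\label{thm3}
Let $I$ be a compact interval, and let $u\in C(I;C^\infty(\T))$ be a real mean-zero solution of the equation in \eqref{BO} with a force $\eta\in L^1(I;C^\infty(\T))$. Then, with an absolute constant $C$,
$$
\int_I\|P_Ku\|^2dt\le C\sup_I\|u\|\,\Big(K|I|+1+K^{-1}\|\eta\|_{L^1(I;L^\infty)}\Big),\qquad K\ge1.
$$
\end{theorem}

\begin{remark}
{\rm Fix a small $c>0$ and then a large $C_1$. Suppose that $M=\|u(t_0)\|\ge1/c$ and that $\|\eta\|_{L^1(I;L^\infty)}\le M/2$ on $I=[t_0,t_0+C_1/M]$. Then $M/2\le\|u\|\le3M/2$ on $I$, and Theorem \ref{thm3} gives a time in $I$ at which $\|P_{cM}u\|\le\frac12\|u\|$.

For the noise of \cite{Zhao} and smooth data, this upgrades unboundedness to
$$\sup_t\|u(t)\|_s/(1+\|u(t)\|)=\infty\quad\text{almost surely},\quad 0<s\le1.$$
Indeed, by \cite[Section 4]{Zhao} there is a first multiple of the period at which $\|u\|_s>M^2$. At that time either $\|u\|\le M$, or the preceding observation applies, provided the force on the next period has norm at most $M/2$. By independence, the probability of this proviso tends to $1$ as $M\to\infty$.}
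\end{remark}

We do not obtain a rate for the noise of \cite{Zhao}. For \eqref{noise}, we leave open whether the lower bounds hold at every large time, and we find the height of the plateau in (ii) only up to constants.

Let us describe the proof. Heuristically, a solution of size $A$ is a gas of about $A$ particles that move freely with velocities $2\lambda_j$. This picture is familiar from the zero-dispersion limit \cite{Gassot,G24} and from the kinetic theory of Calogero particles \cite{BKMC}. Free transport homogenizes the gas in space, and the force then makes the velocities diffuse. The difficulty is to justify this for a time of order $A^2$, while the nonlinear time scale is $A^{-1}$, and at all length scales down to $A^{-1}$.

We use the Baker-Akhiezer function $(L-\zeta)^{-1}1$ of \cite{NS}, whose logarithm is a version of the transformation of \cite{BK,Nak}. We also use the Markov-Krein correspondence \cite{Kerov}, which was applied to the BO equation by Moll \cite{Moll}. The new point is to evaluate the Baker-Akhiezer function at distance about $1/K$ from the unit circle, with $|\im\zeta|\gtrsim K$. There it has no zeros, however large $u$ is, and its logarithm is a phase-space density with uniform bounds. It obeys a virial identity (Lemma \ref{virial}), which takes the place of a velocity averaging lemma \cite{GLPS}. This identity yields the upper bound in (ii). It also shows that $\rho$ solves the heat equation up to small errors, down to scales of order one (Proposition \ref{local}). The lower bound in (ii) comes from the dilute part of the gas. A phase-space cell cannot hold a small fraction of a particle, so a low density must fluctuate (Lemma \ref{quant}).

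\medskip

Section \ref{S2} contains the estimates on the Lax operator, and Section \ref{S3} treats the Cauchy problem. Theorems \ref{thm3}, \ref{thm2} and \ref{thm1} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}, respectively.

\medskip

\noindent{\bf Notation.}
\begin{itemize}
\item $[f]=\frac1{2\pi}\int_\T f$, $\langle f,g\rangle=[f\bar g]$, $\|f\|_s^2=\sum_k(1+k^2)^s|\widehat f(k)|^2$ and $D=-i\partial_x$.
\item $\Pi$ is the projection on the Hardy space $L^2_+$ of the modes $k\ge0$. Elements of $L^2_+$ are identified with holomorphic functions in the unit disc, where $D=z\partial_z$. We write $\Toe_f\phi=\Pi(f\phi)$ and $S=\Toe_{e^{ix}}$.
\item For $K\ge1$, $\Gamma_K$ is the circle $|z|^2=K/(K+1)$ with normalized arc length. We write $[\,\cdot\,]_K$ for the mean on $\Gamma_K$ and $\|\cdot\|_{\Gamma_K}$ for the $L^2$-norm. Note that $e^{-1}\le|z|^{2K}\le\frac12$ on $\Gamma_K$.
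\item $\|\cdot\|_{\rm tr}$ and $\|\cdot\|_{\rm HS}$ are the trace and Hilbert-Schmidt norms.
\item For a functional $G$ and real $f$, $\delta_f^jG(v)=\partial_\alpha^jG(v+\alpha f)|_{\alpha=0}$.
\item $C$ and $c$ denote positive deterministic constants that do not depend on the solution. We write $a\asymp b$ if $cb\le a\le Cb$.
\end{itemize}

\section{Lax operator of the BO equation}\label{S2}

The function $v=u/2$ solves
$$\partial_tv+\partial_x(|D|v+v^2)=\eta/2.$$
A dot will denote the derivative of a functional along the unforced vector field $-\partial_x(|D|v+v^2)$. In this section $v$ is any smooth real function of mean zero. Set
$$L=D+\Toe_v,\qquad v_+=\Pi v=L1,\qquad R=R_\zeta=(L-\zeta)^{-1}.$$
The operator $L$ is self-adjoint on $L^2_+$, with eigenvalues $\lambda_j\ge j-\|v\|_{L^\infty}$. Unless otherwise stated, $\zeta=\lambda+ih$ with $h\ge1$, and $Q=\im R=hR^*R$.

The Lax equation reads $\dot L=[i(\Toe_{|D|v}+\Toe_v^2),L]$; see \cite{GK} or \cite[Theorem 2]{G23}, where the unknown is $-v(-t)$. Subtracting $iL^2$ from the first entry gives
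\begin{equation}\label{lax}
\dot L=[\mathcal B,L],\qquad\mathcal B=i(D^2-2DL+2\Toe_{Dv_+}),\qquad\mathcal B1=0.
\end{equation}
Since $\mathcal B$ is skew-symmetric, $\langle R_\zeta1,1\rangle$ and $\langle L^n1,1\rangle$ are conserved by the unforced flow.

For $|z|<1$ define
$$
e_z=\frac{\sqrt{1-|z|^2}}{1-\bar ze^{ix}},\quad b_z=\frac{e^{ix}-z}{1-\bar ze^{ix}},\quad V_z=\Toe_{|e_z|^2},\quad g_z(\zeta)=\langle R_\zeta e_z,e_z\rangle.
$$
Let $\theta_z=\arg g_z\in(0,\pi)$, and abbreviate $F=\log g_0$, $\theta=\theta_0$. We shall often use
\begin{equation}\label{ward}
\|R_\zeta e_z\|^2=\|R_{\bar\zeta}e_z\|^2=h^{-1}|g_z|\sin\theta_z,\qquad\|R_{\zeta-1}\phi\|\le2\|R_\zeta\phi\|.
\end{equation}
Since $|e_z|^2$ is the Poisson kernel,
\begin{equation}\label{poisson}
V_z=\sum_{k\in\Z}r^{|k|}e^{-ik\alpha}\Toe_{e^{ikx}}\quad(z=re^{i\alpha}),\qquad0\le V_z\le8K\quad(z\in\Gamma_K).
\end{equation}

We recall the Markov-Krein correspondence \cite{AD,Kerov}, applied to the spectral measure of the unit vector $e_z$. All its moments $m_n(z)=\langle L^ne_z,e_z\rangle$ are finite. There is a function $\chi_z$ with $0\le\chi_z+1_{\{y>0\}}\le1$ such that
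\begin{equation}\label{MK}
\log g_z(\zeta)+\log(-\zeta)=\int_\R\frac{\chi_z(y)}{y-\zeta}dy,\qquad\im\zeta>0.
\end{equation}
The integrals $p_n(z)=-n\int y^{n-1}\chi_zdy$ converge absolutely. As $\zeta\to i\infty$, \eqref{MK} has the asymptotic expansion $\sum_{n\ge1}p_n(z)/(n\zeta^n)$, whose formal exponential is $\sum_{n\ge0}m_n(z)\zeta^{-n}$. Thus $m_n$ is a polynomial of weight $n$ in the $p_j$ (where $p_j$ has weight $j$), and conversely. Moreover $p_{2n}(z)=2n\int|y|^{2n-1}|\chi_z|dy$ and $|\chi_z|\le1$. Consequently, for $1\le j\le2n$,
\begin{equation}\label{bath}
|p_j(z)|\le j\int|y|^{j-1}|\chi_z|dy\le C_np_{2n}(z)^{j/2n},\qquad p_{2n}(z)\asymp m_{2n}(z),
\end{equation}
with constants depending only on $n$. Formula \eqref{theta} below shows that $\chi_0=\rho-1_{\{y>0\}}$, so $p_n(0)$ is the quantity $p_n$ of \eqref{rho}. We write $m_n=m_n(0)$.

\begin{lemma}\label{traces}
For all $h>0$,
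\begin{equation}\label{theta}
\theta(\lambda+ih)=\int_\R\frac{h\rho(y)}{(y-\lambda)^2+h^2}dy.
\end{equation}
For $h\ge1$ and smooth real $f$,
\begin{gather}
\|R\|_{\rm HS}^2+\|R-SRS^*\|_{\rm tr}\le C\theta/h,\label{tr}\\
\delta_fF=-\int_0^1\Tr(\Toe_fR_{\zeta-s}^2)ds,\qquad|\delta_f^2F+\partial_\zeta\delta_{f^2}F|\le C_fh^{-3}.\label{varF}
\end{gather}
For $z\in\Gamma_K$ and $h\ge16K$,
\begin{equation}\label{density}
\theta_z\ge\tfrac49\Tr(V_zQ),\qquad|\partial_\zeta\log g_z-\Tr(V_zR^2)|\le CK^2h^{-2}.
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
The operator $U=\Toe_{b_z}$ is an isometry onto $e_z^\perp$. It satisfies $U^*\Toe_fU=\Toe_f$ and $U^*LU=L+V_z$. With $\widetilde R=(L+V_z-\zeta)^{-1}$, the Schur complement formula reads
\begin{equation}\label{schur}
R-U\widetilde RU^*=g_z^{-1}\langle R\,\cdot,e_z\rangle Re_z.
\end{equation}
The difference $R-\widetilde R=RV_z\widetilde R$ is of trace class, and hence so is $\widetilde R-U\widetilde RU^*$. In the orthonormal basis $(U^ne_z)_{n\ge0}$, the trace of $\Toe_f(\widetilde R-U\widetilde RU^*)$ telescopes, and it vanishes because $\widetilde R$ is compact. Therefore
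\begin{equation}\label{traceid}
g_z^{-1}\langle R\Toe_fRe_z,e_z\rangle=\Tr\big(\Toe_f(R-\widetilde R)\big).
\end{equation}
For $f=1$ this gives
$$\partial_\zeta\log g_z=\Tr(R-\widetilde R)=\int_0^1\Tr\big(V_z(L+sV_z-\zeta)^{-2}\big)ds.$$
Integrate in $\zeta$ from a real point below the spectrum and take imaginary parts. We obtain a formula of Birman-Solomyak type,
$$\theta_z=\int_0^1\Tr\big(V_z\im(L+sV_z-\zeta)^{-1}\big)ds.$$
If $z\in\Gamma_K$ and $h\ge16K$, then $\|RV_z\|\le\frac12$. Since $(L+sV_z-\zeta)^{-1}=(1+sRV_z)^{-1}R$, its imaginary part is at least $\frac49Q$. This is the first part of \eqref{density}.

For $z=0$ we have $U=S$, $V_0=1$ and $\widetilde R=R_{\zeta-1}$, and the last display becomes \eqref{theta}. For $h\ge1$ the kernel in \eqref{theta} varies by a bounded factor on unit intervals, so $h\|R\|_{\rm HS}^2=\Tr Q\le C\theta$. By \eqref{schur} and \eqref{ward},
$$\|R-SRS^*\|_{\rm tr}\le h^{-1}\sin\theta+\|R_\zeta R_{\zeta-1}\|_{\rm tr}\le C\theta/h.$$
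This proves \eqref{tr}. The second part of \eqref{density} now follows from $R-\widetilde R=RV_zR-RV_z\widetilde RV_zR$.

Since $\delta_fR=-R\Toe_fR$, the first part of \eqref{varF} is \eqref{traceid} at $z=0$. Differentiating it gives
$$
\delta_f^2F=2\int_0^1\Tr(\Toe_fR_{\zeta-s}\Toe_fR_{\zeta-s}^2)ds,\qquad-\partial_\zeta\delta_{f^2}F=2\int_0^1\Tr(\Toe_{f^2}R_{\zeta-s}^3)ds.
$$
We have $[R,S]=(R-SRS^*)S$ and $[S^*,R]=S^*(R-SRS^*)$. Hence \eqref{tr} implies $\|[R,\Toe_f]\|_{\rm tr}\le Ch^{-1}\sum_k|k\widehat f(k)|$. Also $\Toe_{f^2}-\Toe_f^2$ is nonnegative, with trace $\sum_{k>0}k|\widehat f(k)|^2$. As $\|R\|\le1/h$, the two integrals differ by at most $C_fh^{-3}$.
\end{proof}

For nonreal $\zeta$, let $\psi_\zeta=R_\zeta1/\langle R_\zeta1,1\rangle$. It is holomorphic in the disc and $\psi_\zeta(0)=1$. The next lemma is the basis of the paper.

\begin{lemma}\label{factor}
Let $h\ge16K$. Then $\psi_\zeta$ and $\psi_{\bar\zeta}$ have no zeros on or inside $\Gamma_K$. Their logarithms $w_\zeta,w_{\bar\zeta}$, normalized to vanish at $z=0$, satisfy on $\Gamma_K$
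\begin{equation}\label{W}
W:=F(\zeta)+w_\zeta(z)+\overline{w_{\bar\zeta}(z)}=\log g_z+\log(1+q_z),
\end{equation}
where
\begin{equation}\label{q}
q_z=K\Big(1-\frac{g_z(\zeta-1)}{g_z(\zeta)}\Big),\qquad|q_z|\le\frac{2K}h\sin\theta_z.
\end{equation}
Moreover,
\begin{equation}\label{Wtr}
\im W\ge\tfrac13\Tr(V_zQ),\qquad|\partial_\zeta W-\Tr(V_zR^2)|\le CK^2h^{-2}.
\end{equation}
For $2\le p<\infty$ and $j=1,2$,
\begin{align}
X_p(K,h):=\sum_\pm\int_\R\|w_{\lambda\pm ih}\|^p_{L^p(\Gamma_K)}d\lambda&\le C_p(\|v\|+h),\label{Xp}\\
\sum_\pm\int_\R\|\delta_f^jw_{\lambda\pm ih}\|^2_{\Gamma_K}d\lambda&\le C\|f\|_{L^\infty}^{2j}h^{-2j}(\|v\|+h).\label{dw}
\end{align}
\end{lemma}

\begin{proof}[\bf Proof]
Take \eqref{schur} with $U=S$ and test it on $e_z$, using $S^*e_z=\bar ze_z$. With $\kappa=|z|^2/(1-|z|^2)$ we find
$$
g_0\,\psi_\zeta(z)\overline{\psi_{\bar\zeta}(z)}=(1+\kappa)g_z(\zeta)-\kappa g_z(\zeta-1)=g_z(\zeta)+\kappa\langle R_\zeta R_{\zeta-1}e_z,e_z\rangle.
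$$
By \eqref{ward}, the last term has modulus at most $2\kappa h^{-1}|g_z|\sin\theta_z$, which is at most $|g_z|/8$ for $\kappa\le K$. So the product does not vanish. Taking logarithms continuously from $z=0$ gives \eqref{W} and \eqref{q}. In particular $|\log(1+q_z)|\le\frac14\sin\theta_z$, and \eqref{density} gives the first part of \eqref{Wtr}.

Each derivative $\delta_f$ inserts a factor $\Toe_f$ and one more resolvent. We bound the two outer resolvents by \eqref{ward} and the others by $1/h$. For $j=1,2$ this yields
\begin{equation}\label{dW}
|\delta_f^j\log g_z|+\frac hK|\delta_f^j\log(1+q_z)|\le C\|f\|_{L^\infty}^jh^{-j}\sin\theta_z.
\end{equation}
Since $\partial_\zeta=-\delta_1$, the second part of \eqref{Wtr} follows from \eqref{density}.

Let $\ell_z$ be the function in \eqref{MK}. By the theorem of M.~Riesz and \eqref{bath},
$$
\int_\R|\ell_z(\lambda+ih)|^pd\lambda\le C_p\|\chi_z\|_{L^1}\le C_p\|Le_z\|\le C_p(K+\|ve_z\|).
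$$
We have $[\|ve_z\|^2]_K=\|v\|^2$ and $\sin\theta_z\le|\ell_z|+h/|\zeta|$. Hence
$$
\int_\R\big[\,|W+\log(-\zeta)|^p+\sin^p\theta_z\big]_K\,d\lambda\le C_p(\|v\|+h).
$$
On $\Gamma_K$, the functions $w_\zeta$ and $\overline{w_{\bar\zeta}}$ are the positive and negative frequency parts of $W+\log(-\zeta)$. These projections are bounded on $L^p$, which gives \eqref{Xp}. In the same way \eqref{dW} gives \eqref{dw}.
\end{proof}

\section{Cauchy problem and conservation laws}\label{S3}

The usual interpolation argument bounds $\|v\|_m$ by conserved quantities up to an error of size $\|v\|^{1+2m}$. That is the size of a single large soliton, and it is too large for our purpose. We need the following homogeneous bound.

\begin{lemma}\label{coercive}
For every integer $m\ge1$, we have $\|\partial_x^mv\|\le C_m(1+p_{4m+2})^{\frac{m+1}{4m+2}}$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $n=2m+1$ and let $K$ be an integer with $K\asymp1+p_{2n}^{1/2n}$.

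{\it Step 1: local moments.} By \eqref{W}, $F=[\log g_z+\log(1+q_z)]_K$. We compare the coefficients of $\zeta^{-2n}$ as $\zeta\to i\infty$. We have
$$
\frac{g_z(\zeta-1)}{g_z(\zeta)}\sim\frac\zeta{\zeta-1}\exp\sum_{j\ge1}\frac{p_j(z)}j\big((\zeta-1)^{-j}-\zeta^{-j}\big).
$$
So $q_z/K$ has no constant term, and its coefficient of $\zeta^{-k}$ is a polynomial of weight at most $k-1$ in the $p_j(z)$. By \eqref{bath},
$$
[p_{2n}(z)]_K\le p_{2n}+C\sum_{l=1}^{2n}K^l\big[(1+p_{2n}(z))^{1-l/2n}\big]_K.
$$
Young's inequality gives $[p_{2n}(z)]_K\le CK^{2n}$, and hence $[\|Le_z\|^{2n}]_K\le CK^{2n}$.

{\it Step 2: local mass.} Since $v$ is real, $\phi=ve_z$ satisfies $\bar b_z\phi=e^{-ix}\bar\phi$. Thus $\|(1-\Pi)\phi\|=\|\Pi(\bar b_z\Pi\phi)\|\le\|\Pi\phi\|$, and so $\|ve_z\|\le C(\|Le_z\|+K)$ on $\Gamma_K$. Divide $\T$ into $K$ equal arcs $J$, and let $M_J$ and $N_J$ be the root mean squares of $v$ and $\partial_x^mv$ on $J$. If $\arg z\in J$, then $|e_z|^2\ge cK$ on $J$. Step 1 therefore gives
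$$K^{-1}\sum_JM_J^{4m+2}\le CK^{4m+2}.$$
The Gagliardo-Nirenberg inequality on $J$ reads $\|v\|_{L^\infty(J)}^{2m}\le C(M_J^{2m}+K^{-m}M_J^{2m-1}N_J)$. Multiply by $M_J^2$, average over $J$ and use the Cauchy-Schwarz inequality. With $a=\|\partial_x^mv\|$ and $b=\|v\|_{L^{2m+2}}^{m+1}$, we get
\begin{equation}\label{ab}
b^2\le C(K^{2m+2}+K^{m+1}a).
\end{equation}

{\it Step 3: conclusion.} By the Leibniz rule, $L^{m+1}1-D^mv_+$ is a linear combination of terms $\Toe_{D^{j_1}v}\cdots\Toe_{D^{j_l}v}1$ with $l\ge2$ and $\sum_i(j_i+1)=m+1$. We use H\"older's inequality, the $L^p$-boundedness of $\Pi$, and
$$\|D^jv\|_{L^{(2m+2)/(j+1)}}\le Ca^{j/m}\|v\|_{L^{2m+2}}^{1-j/m}.$$
They bound the norm of such a term by $Ca^\vartheta b^{1-\vartheta}$, with $\vartheta=(m+1-l)/m<1$. By \eqref{bath}, $\|L^{m+1}1\|\le CK^{m+1}$. Hence $a\le C(K^{m+1}+b)$, and \eqref{ab} gives $a\le CK^{m+1}$.
\end{proof}

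From now on $f_l=\varphi_l/2$, the time $T$ runs through the powers of $2$, and
$$A=\sqrt T.$$
A statement holds {\it eventually} if, almost surely, it holds for all sufficiently large such $T$.

\begin{proposition}\label{cauchy}
Problem \eqref{BO},\eqref{noise} has a unique adapted solution in $C([0,\infty);C^\infty(\T))$. For each $n\ge1$, eventually
\begin{equation}\label{crude}
\sup_{[0,T]}p_{2n}\le T^n\log^2T.
\end{equation}
\end{proposition}

\begin{proof}[\bf Proof]
The function $v-\sum_l\beta_lf_l$ solves a BO equation with additional transport, potential and source terms, whose coefficients are smooth in $x$ and continuous in $t$. The classical energy method \cite{Saut}, applied pathwise, gives a unique smooth solution up to a stopping time $t_*$, which is finite only if the $H^2$-norm becomes unbounded. For a smooth functional $G$, It\^o's formula reads
\begin{equation}\label{ito}
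dG=\Big(\dot G+\tfrac12\sum_l\delta_{f_l}^2G\Big)dt+\sum_l\delta_{f_l}G\,d\beta_l.
\end{equation}

We apply it to $m_{2n}=\|L^n1\|^2$. Put $a=1+m_{2n}^{1/2n}$ and $\|\phi\|_{(j)}=\sum_{i=0}^ja^{-i}\|L^i\phi\|$, so that $\|1\|_{(n)}\le n+1$. From $S^*LS=L+1$ we get $LS=S(L+1)+\langle S\,\cdot,L1\rangle1$. Iterating and taking adjoints,
\begin{align*}
LS^k&=S^k(L+k)+\sum_{i=0}^{k-1}\langle S^{k-i}\cdot,L1\rangle S^i1,\\
LS^{*k}&=S^{*k}(L-k)-\sum_{i=0}^{k-1}\langle\cdot,S^i1\rangle S^{*(k-i)}L1.
\end{align*}
By induction on $j\le n$, the operators $S^k$ and $S^{*k}$ have norm at most $C_nk^j$ for $\|\cdot\|_{(j)}$, for all $k\ge1$. Hence $\Toe_f$ has norm at most $C_{n,f}$ for these norms when $f$ is smooth. It follows that $\|\delta_f^j(L^n1)\|\le Ca^{n-j}$ for $j=1,2$. Since $\dot m_{2n}=0$, the drift of $m_{2n}$ is at most
$$Ca^{2n-2}\le T^{-1}(m_{2n}+C'T^n).$$
Thus $e^{-t/T}(m_{2n}+C'T^n)$ is a nonnegative local supermartingale on $[0,t_*)$, and
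$$
\Pb\Big\{\sup_{t<T\wedge t_*}m_{2n}>y\Big\}\le e\big(m_{2n}|_{t=0}+C'T^n\big)/y.
$$
By \eqref{bath} and Lemma \ref{coercive}, $t_*=\infty$ almost surely. The Borel-Cantelli lemma gives \eqref{crude}.
\end{proof}

\section{Transfer of energy to high frequencies}\label{S4}

For $h\ge32K$ we introduce the functional
$$
E=E_{K,h}(v)=\sum_\pm\pm\int_\R\langle D^{-1}w_{\lambda\pm ih},w_{\lambda\pm ih}\rangle_{L^2(\Gamma_K)}d\lambda.
$$
By \eqref{Xp} and \eqref{dw},
\begin{equation}\label{Ebound}
|\delta_f^jE|\le C\|f\|_{L^\infty}^jh^{-j}(\|v\|+h),\qquad j=0,1,2.
\end{equation}
The same bounds allow us to apply the chain rule, or \eqref{ito}, for fixed $\lambda$ and then to integrate in $\lambda$.

\begin{lemma}[Virial identity]\label{virial}
For $h\ge32K$,
$$
\big|\dot E-4hX_2(K,h)+8\pi\|v_+\|_{\Gamma_K}^2\big|\le CKX_3(2K,h).
$$
\end{lemma}

\begin{proof}[\bf Proof]
Here $\zeta=\lambda\pm ih$. By \eqref{lax}, $\phi=R_\zeta1$ satisfies $\dot\phi=\mathcal B\phi$. Since $DL\phi=\zeta D\phi$ and $\phi(0)$ is conserved, $w=w_\zeta$ solves
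$$\dot w=-2iD(\zeta w-v_+)+iD^2w+i(Dw)^2.$$
With inner products taken on $\Gamma_K$, and because $\langle Dw,w\rangle$ is real,
\begin{equation}\label{pointvir}
2\operatorname{Re}\langle D^{-1}\dot w,w\rangle=\pm4h\|w\|_{\Gamma_K}^2-4\im\langle v_+,w\rangle-2\im\langle D^{-1}(Dw)^2,w\rangle.
\end{equation}

Applying $S^*$ to $(L-\zeta)\psi_\zeta={\rm const}$ gives $\psi_\zeta=1-SR_{\zeta-1}S^*v_+$. We use the identity $R_\zeta=-\zeta^{-1}-\zeta^{-2}L+\zeta^{-2}R_\zeta L^2$ on smooth vectors. For fixed $v$ it yields
\begin{equation}\label{asym}
w_\zeta=v_+/\zeta+O(|\zeta|^{-2})\quad\text{on }\Gamma_K,\text{ as }|\zeta|\to\infty\text{ with }|\im\zeta|\ge16K.
\end{equation}
By Cauchy's theorem, $\int_{-\Lambda}^\Lambda w_{\lambda\pm ih}d\lambda\to\mp i\pi v_+$ as $\Lambda\to\infty$. So the second term on the right of \eqref{pointvir} integrates to $\mp4\pi\|v_+\|_{\Gamma_K}^2$.

For the last term, write $D^{-1}(Dw)^2(z)=\int_0^1sz^2(\partial_zw)(sz)^2ds$. The distance from $s\Gamma_K$ to $\Gamma_{2K}$ is at least $c(1-s+1/K)$. Cauchy's formula and Young's convolution inequality thus give
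$$
\|D^{-1}(Dw)^2\|_{L^{3/2}(\Gamma_K)}\le C\int_0^1\frac{ds}{(1-s+1/K)^2}\|w\|_{L^3(\Gamma_{2K})}^2\le CK\|w\|^2_{L^3(\Gamma_{2K})}.
$$
Since $\|w\|_{L^3(\Gamma_K)}\le\|w\|_{L^3(\Gamma_{2K})}$, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
The claim is trivial if $K\ge\sup_I\|u\|$. Otherwise take $h=32K$ and integrate $\frac d{dt}E=\dot E+\delta_{\eta/2}E$ over $I$. Lemma \ref{virial}, \eqref{Xp} and \eqref{Ebound} give the stated bound for $\int_I\|v_+\|_{\Gamma_K}^2dt$. Finally, $\|P_Ku\|^2\le8e\|v_+\|_{\Gamma_K}^2$.
\end{proof}

We return to the force \eqref{noise}. Suppose that for each $T$ we are given at most $T^C$ real continuous local martingales $M$ with $M_0=0$, each with a deterministic number $\Lambda>0$. Then eventually all of them satisfy
\begin{equation}\label{mart}
\langle M\rangle_T\le\Lambda^2\quad\Longrightarrow\quad\sup_{[0,T]}|M|\le\Lambda\log T.
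\end{equation}
Indeed, by the exponential martingale inequality each implication fails with probability at most $2\exp(-\frac12\log^2T)$.

\begin{proposition}\label{upper}
Eventually,
\begin{equation}\label{LLN}
\sup_{t\le T}\big|\|u(t)\|^2-\sigma^2t\big|\le CT^{3/4}\log^{3/2}T,
\end{equation}
and for all intervals $I\subset[0,T]$ and all $K\ge1$,
\begin{equation}\label{up}
c\int_I\|P_Ku\|^2dt\le\int_I\|v_+\|_{\Gamma_K}^2dt\le CA\Big(K|I|+\frac{A\log T}K\Big).
\end{equation}
If moreover $K,h$ are integers with $32K\le h\le A$, then
\begin{gather}
\Big|\int_I\big(4hX_2(K,h)-8\pi\|v_+\|_{\Gamma_K}^2\big)dt\Big|\le CK\int_IX_3(2K,h)dt+CA\Big(\frac{|I|}{h^2}+\frac{A\log T}h\Big),\label{svir}\\
\int_0^TX_2(K,h)dt\le CTAK/h.\label{small}
\end{gather}
\end{proposition}

\begin{proof}[\bf Proof]
Let $N$ be either $A$ or $A\log T$, and suppose that eventually $\sup_{[0,T]}\|v\|\le CN$. Apply \eqref{ito} to $E_{K,h}$ for integers with $32K\le h\le N$. By \eqref{Ebound}, we have $|E|\le CN$, the It\^o correction is at most $CN/h^2$, and the martingale part has quadratic variation at most $C(AN/h)^2$. Lemma \ref{virial} and \eqref{mart} then give \eqref{svir} with the last prefactor $CA$ replaced by $CN$. Taking $h=32K$ and using \eqref{Xp}, we get \eqref{up} with the same replacement. That bound is trivial when $32K>N$, and it extends to real $K$ by monotonicity.

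By \eqref{crude} with $n=1$, we may first take $N=A\log T$. Thus $\int_0^T|\widehat u(k)|^2dt\le C|k|T^{3/2}\log T$ for all $k\ne0$. Now
$$d\|u\|^2=\sigma^2dt+2\sum_l\langle u,\varphi_l\rangle d\beta_l.$$
Since the $\varphi_l$ are smooth, the martingale has quadratic variation at most $CT^{3/2}\log T$, and \eqref{mart} gives \eqref{LLN}. We may therefore take $N=A$, which proves \eqref{up} and \eqref{svir}. These two bounds and \eqref{Xp} imply \eqref{small}.
\end{proof}

\section{Gaussian limit shape via random perturbation}\label{S5}

A prime now denotes $\partial_\zeta$. Define the deterministic function $G$ and the error $\Delta$ by
$$
G(t,\zeta)=-\E\log\big(\tfrac12\sigma\sqrt t\,Y-\zeta\big),\qquad\Delta=F-G=\int_\R\frac{\rho(y)-\Phi_t(y)}{y-\zeta}dy.
$$
Then $\partial_tG=\frac{\sigma^2}8G''$. Let $\omega(\zeta)=A/(\zeta+iA)$ and $|\Psi|_h=\|\omega\Psi\|_{L^2(\R+ih)}$. Note that $|1|_h^2\le\pi A$ and $|\omega^{(j)}|\le CA^{-j}|\omega|$ for $j=1,2$. By \eqref{bath} and \eqref{LLN}, eventually
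\begin{equation}\label{trivial}
|\Delta|_h^2\le C\|\rho-\Phi_t\|_{L^2(\R)}^2\le CA\qquad(t\le T,\ h>0).
\end{equation}
The function $\omega\Delta$ belongs to the Hardy class of the upper half-plane. By the Paley-Wiener theorem, $|\Delta|_h$ is nonincreasing in $h$, and for $h\le A$,
\begin{equation}\label{PW}
h|\Delta'|_h\le C|\Delta|_{h/2},\qquad|\Delta|_h\le|\Delta|_{2h}+h|\Delta'|_h+ChA^{-1/2}.
\end{equation}

\begin{proposition}\label{local}
Let $h_*$ be the power of $2$ in $(\frac12A^{3/4},A^{3/4}]$. Eventually, for all dyadic $h\ge1$,
$$
\sup_{[0,T]}|\Delta|_{h_*}^2\le CA^{9/10},\qquad\frac1T\int_0^T|\Delta|_h^2dt\le C\Big(\frac Ah+A^{9/10}\Big).
$$
\end{proposition}

\begin{proof}[\bf Proof]
By \eqref{trivial} and monotonicity, it suffices to consider dyadic $h$ with $2\le h\le h_*$.

{\it Step 1: the noise coefficients are small.} We claim that for each fixed smooth real $f$ of mean zero,
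\begin{equation}\label{coef}
\int_0^T|\delta_fF|_h^2dt\le C_fTAh^{-3}.
\end{equation}
Let $\tau_k(\zeta)=\Tr(\Toe_{e^{ikx}}R_\zeta^2)$ and $K=|k|\ge1$. If $64K>h$, then \eqref{tr} gives $|\tau_k|_h^2\le CAh^{-2}\le CAKh^{-3}$. If $64K\le h$, we take Fourier coefficients on $\Gamma_K$ in the second part of \eqref{Wtr}. By \eqref{poisson},
$$
|\tau_k(\zeta)|\le C\big(\|w'_\zeta\|_{\Gamma_K}+\|w'_{\bar\zeta}\|_{\Gamma_K}+K^2h^{-2}\big).
$$
By \eqref{asym}, $w$ is of Hardy class in each half-plane $\pm\im\zeta>h/2$. Hence
$$|\tau_k|_h^2\le Ch^{-2}X_2(K,h/2)+CAK^4h^{-4}.$$
By \eqref{small}, in both cases $\int_0^T|\tau_k|_h^2dt\le Ck^4TAh^{-3}$. Summing against $\widehat f(k)$ in \eqref{varF} gives \eqref{coef}.

{\it Step 2: energy estimate.} Write $\sum_{l=1}^df_l^2=\sigma^2/4+f_0$, so that $[f_0]=0$. We have $\dot F=0$ and $\delta_1F=-F'$. By \eqref{ito} and \eqref{varF},
$$
d\Delta=\Big(\frac{\sigma^2}8\Delta''-\frac12(\delta_{f_0}F)'+O(h^{-3})\Big)dt+\sum_{l=1}^d\delta_{f_l}F\,d\beta_l,
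$$
uniformly in $\lambda$. Apply It\^o's formula to $|\Delta|_h^2$, integrate by parts in $\lambda$ in the first two terms, and use Young's inequality. We get
$$
d|\Delta|_h^2+\frac{\sigma^2}8|\Delta'|_h^2dt\le C\Big(\frac{|\Delta|_h^2}T+\sum_{l=0}^d|\delta_{f_l}F|_h^2+\frac A{h^3}\Big)dt+dM.
$$
The first term on the right comes from derivatives of $\omega$, and the third from \eqref{trivial}. By \eqref{trivial} and \eqref{coef}, $\langle M\rangle_T\le CA^4h^{-3}$. The initial value of $|\Delta|_h^2$ is at most $C\|u_0\|$, which is less than $\log T$ for large $T$. Now \eqref{mart} and Gronwall's inequality give
\begin{equation}\label{energy}
\sup_{[0,T]}|\Delta|_h^2+\int_0^T|\Delta'|_h^2dt\le C\big(A^3h^{-3}+A^2h^{-3/2}\log T\big).
\end{equation}
For $h=h_*$ the right side is at most $CA^{7/8}\log T$. This proves the first assertion.

{\it Step 3: descent to small scales.} By \eqref{energy}, the norm of $h|\Delta'|_h$ in $L^2([0,T],dt/T)$ is at most $C(A/h)^{1/2}+Ch^{1/4}\log^{1/2}T$. Summing the second inequality of \eqref{PW} over the dyadic scales between $h$ and $h_*$ gives the second assertion.
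\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Fix $n\ge1$ and let $t\in[T/2,T]$. Put $\varepsilon=1/(40(n+1))$ and $\Lambda=A^{1+\varepsilon}$. By \eqref{crude} for $p_{2n}$, eventually
\begin{equation}\label{tail}
\int_{|y|>\Lambda}|y|^{n-1}|\rho-\Phi_t|dy\le C\Lambda^{-n}A^{2n}\log^2T=o(A^n).
\end{equation}
Let $\phi$ be Lipschitz and supported in $[-2\Lambda,2\Lambda]$. It differs from its Poisson extension at height $h_*$ by at most $h_*\|\partial_y\phi\|_{L^2}$ in $L^2(\R)$. The Poisson extension of $\rho-\Phi_t$ is $\pi^{-1}\im\Delta$, and $|\omega|\ge cA^{-\varepsilon}$ at height $h_*$ over the support of $\phi$. Proposition \ref{local} and \eqref{trivial} thus give
\begin{equation}\label{test}
\Big|\int\phi\,(\rho-\Phi_t)dy\Big|\le C\big(A^{\varepsilon+9/20}\|\phi\|_{L^2}+A^{5/4}\|\partial_y\phi\|_{L^2}\big).
\end{equation}
Let $\phi$ be $y^{n-1}$ times a smooth cutoff at scale $\Lambda$ that equals $1$ on $[-\Lambda,\Lambda]$. Then the right side is $O(A^{n-1/40})$. With \eqref{tail},
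$$
p_n(t)=-n\int y^{n-1}(\Phi_t-1_{\{y>0\}})dy+o(A^n)=\E\big(\tfrac12\sigma\sqrt t\,Y\big)^n+o(A^n).
$$

Next take $n=1$ and $|y|\le\Lambda$. Let $\phi$ equal $1$ on $[-\Lambda,y]$ and decrease linearly to $0$ over a length $A^{9/10}$ on each side. Then \eqref{test} and \eqref{tail} show that $\int_{-\infty}^y(\rho-\Phi_t)=o(A)$, uniformly in $y$. By \eqref{tail} this extends to all $y\in\R$. Since $\rho\le1$, the intervals in \eqref{rho} are disjoint, so $\int_{-\infty}^y\rho$ differs from $\#\{j;\lambda_j\le y\}$ by at most $1$.
\end{proof}

\section{Energy spectrum}\label{S6}

It remains to show that every range of frequencies below $\sqrt t$ keeps its share of the energy. The following deterministic lemma says that $w$ cannot be small where the density $\theta$ is low and slowly varying.

\begin{lemma}\label{quant}
There are absolute constants $c_0,C_0>0$ such that, for every integer $K\ge1$ and $h\ge16K$, with $\varepsilon=K/h$,
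$$
\theta^2+\|w_\zeta\|_{\Gamma_K}^2+\|w_{\bar\zeta}\|_{\Gamma_K}^2\ge c_0\varepsilon(\theta-h|F'|)-C_0\varepsilon^2\theta.
$$
\end{lemma}

\begin{proof}[\bf Proof]
We have $\im W=\theta+\im(w_\zeta-w_{\bar\zeta})$, where $w_\zeta-w_{\bar\zeta}$ is holomorphic in $z$ and vanishes at $0$. So the left side is at least $\|\im W\|_{\Gamma_K}^2$, and by \eqref{Wtr} it is at least $\frac19[(\Tr V_zQ)^2]_K$. A nonnegative operator $B$ satisfies $(\Tr B)^2\ge\Tr B^2$. Applying this to $Q^{1/2}V_zQ^{1/2}$ and using \eqref{poisson},
$$
[(\Tr V_zQ)^2]_K\ge\sum_{k\in\Z}\Big(\frac K{K+1}\Big)^{|k|}\Tr\big(Q\Toe_{e^{ikx}}Q\Toe_{e^{ikx}}^*\big)\ge e^{-1}\sum_{k=1}^K\Tr(QS^kQS^{*k}),
$$
since all terms are nonnegative. By \eqref{tr}, $\|Q-S^kQS^{*k}\|_{\rm tr}\le Ck\theta/h$. As $\|Q\|\le1/h$, the last sum is at least $K\Tr Q^2-C\varepsilon^2\theta$. Finally, by \eqref{theta},
$$
\Tr Q^2=\sum_j\frac{h^2}{((\lambda_j-\lambda)^2+h^2)^2}\ge c\int\frac{h^2\rho(y)\,dy}{((y-\lambda)^2+h^2)^2}=\frac c{2h}(\theta-h\partial_h\theta),
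$$
and $|\partial_h\theta|\le|F'|$.
\end{proof}

\begin{proposition}\label{lower}
There are $K_1,c_1>0$ such that eventually
$$\avg{\|v_+\|_{\Gamma_K}^2}\ge c_1KA$$
for all $t\in[T/4,T/2]$ and all dyadic $K\in[K_1,c_1A]$.
\end{proposition}

\begin{proof}[\bf Proof]
Let $\varepsilon\le2^{-8}$ be a small negative power of $2$, to be fixed below. Let $K\ge1$ be dyadic, with $h=K/\varepsilon\le A$. Constants do not depend on $\varepsilon$ unless this is indicated. Put
$$
x_j=A^{-1}\avg{X_2(2^jK,h)}\quad(0\le j\le4),\qquad y=(hA)^{-1}\avg{\|v_+\|_{\Gamma_{8K}}^2}.
$$

{\it Step 1: a lower bound for $x_0$.} Let $\mu=c_0\varepsilon/32$ and assume $C_0\varepsilon\le c_0/4$. By Lemma \ref{quant},
\begin{equation}\label{good}
\mu\le\theta\le4\mu,\quad h|F'|\le\mu/2\quad\Longrightarrow\quad\|w_\zeta\|_{\Gamma_K}^2+\|w_{\bar\zeta}\|_{\Gamma_K}^2\ge c\varepsilon^2.
\end{equation}
For $\tau\in[t,2t]$, consider the interval $J_\tau=\{\lambda;\,2\mu\le\pi\Phi_\tau(\lambda)\le3\mu\}$. Its length is at least $c\varepsilon A$, and $|\omega|\ge c(\varepsilon)$ on $J_\tau+ih$. The Stieltjes transform of the standard Gaussian is bounded, so $|G'|\le C/A$ in the upper half-plane. Hence, if $h\le c(\varepsilon)A$,
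$$h|G'|+|\im G(\tau,\lambda+ih)-\pi\Phi_\tau(\lambda)|\le\mu/4.$$
So the hypothesis of \eqref{good} holds at every $\lambda\in J_\tau$ where $|\Delta|+h|\Delta'|\le\mu/4$. By Proposition \ref{local}, \eqref{PW} and Chebyshev's inequality, the time average of the measure of the remaining part of $J_\tau$ is at most $C(\varepsilon)(A/h+A^{9/10})$. Therefore, eventually,
\begin{equation}\label{x0}
x_0\ge c\varepsilon^3\qquad\text{if }h_0(\varepsilon)\le h\le c(\varepsilon)A.
\end{equation}
We may assume $h_0(\varepsilon)\ge\varepsilon^{-4}$.

{\it Step 2: iterating the virial identity.} By H\"older's inequality, $X_3\le X_2^{9/10}X_{12}^{1/10}$. Apply \eqref{svir} on $[t,2t]$ with $2^jK$ in place of $K$, and use \eqref{Xp} and Jensen's inequality. We get
$$
x_4\le C,\qquad x_j\le C\big(y+h^{-1}+\varepsilon x_{j+1}^{9/10}\big)\quad(0\le j\le3).
$$
Suppose that $y\le\varepsilon^4$, with $h$ as in \eqref{x0}. Then successively
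$$x_3\le C\varepsilon,\qquad x_2\le C\varepsilon^{1.9},\qquad x_1\le C\varepsilon^{2.71},\qquad x_0\le C\varepsilon^{3.4}.$$
We fix $\varepsilon$ so small that this contradicts \eqref{x0}. Then $y>\varepsilon^4$ throughout the range of \eqref{x0}, which is the assertion for $8K$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Given a large $t$, choose $T$ with $t\in[T/4,T/2]$. Then $A\asymp\sqrt t$.

(i) The first bound follows from \eqref{LLN}. Theorem \ref{thm2} and Lemma \ref{coercive} give the second for integer $s$, and interpolation gives it for all $s\ge0$.

(ii) The upper bound, for all $K\ge1$, follows from \eqref{up} and (i). For the lower bound, note that for $\Lambda\ge1$,
$$
\|v_+\|_{\Gamma_K}^2\le\|P_{\Lambda K}u\|^2+\sum_{j\ge0}2^{-2^j\Lambda}\|P_{2^{j+1}\Lambda K}u\|^2.
$$
By the upper bound, the time average of the sum is at most $C\Lambda2^{-\Lambda}KA$. We fix $\Lambda$ so that this is at most $\frac12c_1KA$. Proposition \ref{lower} then gives $\avg{\|P_{\Lambda K}u\|^2}\ge\frac12c_1KA$ for dyadic $K\in[K_1,c_1A]$. Since $\|P_Ku\|$ is nondecreasing in $K$, the lower bound follows for all $K\ge K_0:=2\Lambda K_1$.

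(iv) Apply \eqref{up} with $I=[t,t+1]$ and $K=\gamma\sqrt t$. For large $t$ it gives $\int_I\|P_Ku\|^2d\tau\le C\gamma t$. So $\|P_Ku(\tau)\|^2\le\sigma^2t/2$ outside a set of measure $C\gamma$. At such times (i) gives $\|(1-P_K)u(\tau)\|^2\ge\sigma^2t/4$, and hence $\|u(\tau)\|_s\ge\frac12\sigma K^s\sqrt t$.

(iii) For $s\ge0$, combine (i) with (iv) for a fixed small $\gamma$. For $s<0$ we have
$$\|u\|_s^2\asymp\sum_{K=1,2,4,\dots}K^{2s}\|P_Ku\|^2.$$
By (ii), whose upper bound holds for all $K\ge1$, the time average of this sum is of order $\sqrt t\sum_KK^{2s}\min\{K,\sqrt t\}$. This gives the three stated cases.
\end{proof}

\end{document}
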